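\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bR{\mathbb{R}}
\def\cN{\mathcal{N}}\def\cF{\mathcal{F}}\def\cL{\mathcal{L}}\def\cC{\mathcal{C}}
\def\cW{\mathcal{W}}\def\cK{\mathcal{K}}\def\cR{\mathcal{R}}\def\cO{\mathcal{O}}
\def\fm{\mathfrak{m}}\def\fn{\mathfrak{n}}
\def\bx{\mathbf{x}}\def\by{\mathbf{y}}\def\bz{\mathbf{z}}
\def\one{\mathbf{1}}\def\eps{\varepsilon}\def\ph{\varphi}\def\wt{\widetilde}
\def\la{\langle}\def\ra{\rangle}
\def\be{\begin{equation}}\def\ee{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\title{Excitation Spectrum for Trapped Bose Gases\\ with Three-Body Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
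\maketitle

\begin{abstract}
We study $N$ trapped bosons in $\bR^3$ with a repulsive three-body interaction of range $N^{-1/2}$, which is the Gross--Pitaevskii scaling for three-body forces. We prove that the excitation energies converge, as $N\to\infty$, to those predicted by Bogoliubov theory. This was conjectured by Nam, Ricaud and Triay. We also show that, at low energies, the expected number of particles outside the condensate stays bounded.
\end{abstract}

\section{Introduction and main result}

Consider $N$ bosons in $\bR^3$, confined by an external field and interacting through a three-body force. In the Gross--Pitaevskii regime they are described by the operator
\be\label{HN}
H_N=\sum_{i=1}^N h_{x_i}+\sum_{i<j<k}V_N(x_i,x_j,x_k),\qquad h=-\Delta+V_{\rm ext},
\ee
on the symmetric space $L^2_s(\bR^{3N})$, where
\[
V_N(x_1,x_2,x_3)=N\,V\big(N^{1/2}(x_1-x_2),N^{1/2}(x_1-x_3)\big).
\]
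We assume that $V\in L^\infty(\bR^6)$ is non-negative with compact support, and that $V_N$ is symmetric in its three arguments. The trap $V_{\rm ext}\in L^\infty_{\rm loc}(\bR^3)$ satisfies $V_{\rm ext}(x)\ge c|x|^\nu$ for some $c,\nu>0$. The scattering equation
\[
\big[-2(\Delta_x+\Delta_y+\nabla_x\cdot\nabla_y)+V(x,y)\big]f(x,y)=0
\]
has a unique solution with $f\to1$ at infinity. It is continuous, with $0<f\le1$, and $b=\int_{\bR^6}Vf$ is the scattering energy of $V$, denoted by $b_{\mathcal M}(V)$ in \cite{NRT1}. The functional $\la u,hu\ra+\frac b6\int|u|^6$ has a unique positive minimizer $\ph_0$ with $\|\ph_0\|_2=1$. We call its minimum $e_{\rm GP}$. There is $\mu_0\in\bR$ such that
\[
D=h+\frac b2\ph_0^4-\mu_0
\]
is non-negative, with kernel spanned by $\ph_0$.

Nam, Ricaud and Triay \cite{NRT1} proved that the ground state energy of \eqref{HN} is $E_N=Ne_{\rm GP}+o(N)$ and that approximate ground states condense into $\ph_0$. They treated the thermodynamic limit in \cite{NRT2}. In \cite[Conjectures 5 and 6]{NRT3} they predicted that the next term in $E_N$ has order $N^{1/2}$, and that the excitation energies are nevertheless of order one and given by Bogoliubov theory \cite{B}. For the homogeneous gas, Brooks \cite{Br2} computed the term of order $N^{1/2}$ and obtained a rate of condensation. The error in his expansion is much larger than the level spacing, and his bound on the number of excited particles grows like a power of $N$. The effective dynamics was recently derived by Triay and Visconti \cite{TV}. To our knowledge, the conjecture on the excitation spectrum has remained open. We prove it here.

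\begin{theorem}\label{thm}
Let $V$ and $V_{\rm ext}$ be as above, and let $E_N=E_N^{(1)}\le E_N^{(2)}\le\dots$ be the eigenvalues of $H_N$. Let $0<e_1\le e_2\le\dots$ be the eigenvalues of
\[
\big(D^{1/2}(D+2b\ph_0^4)D^{1/2}\big)^{1/2}\qquad\text{on }\{\ph_0\}^\perp,
\]
and let $0=E^{(1)}_{\rm Bog}\le E^{(2)}_{\rm Bog}\le\dots$ list the finite sums $\sum_in_ie_i$ with $n_i\in\{0,1,2,\dots\}$. All three lists count multiplicity. Then, for every $j$,
\be\label{main1}
\lim_{N\to\infty}\big(E_N^{(j)}-E_N\big)=E^{(j)}_{\rm Bog}.
\ee
Moreover, let $\ph_N>0$ be the normalized eigenfunction, with the largest eigenvalue, of the one-particle density matrix of the ground state. Then $\ph_N\to\ph_0$ in $L^2(\bR^3)$, and there are $c,C>0$ such that, for large $N$,
\be\label{main2}
H_N-E_N\ge c\sum_{i=1}^N\big(1-|\ph_N\ra\la\ph_N|\big)_i-C.
\ee
\end{theorem}

{\it Remark:} For two-body interactions, the analogue of \eqref{main1} was shown in \cite{S,GS,LNSS} in the mean-field regime. In the Gross--Pitaevskii regime it was shown in \cite{BBCS} on the torus and in \cite{NT,BSS} for traps, and beyond that regime in \cite{BCS,Br1}. All these proofs determine the ground state energy up to $o(1)$. Our proof does not compute $E_N$ beyond the leading order.

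\medskip

{\it Remark:} By \eqref{main2}, a state with energy $E_N+\cO(1)$ has on average $\cO(1)$ particles outside $\ph_N$. This is the rate of condensation predicted by Bogoliubov theory. We do not prove \eqref{main2} with $\ph_0$ in place of $\ph_N$, and we give no rate in \eqref{main1}.

\medskip

The plan of the proof resembles that of the work of Brennecke, Caporaletti and Schlein \cite{BCS} on two-body gases beyond the Gross--Pitaevskii regime. They first renormalize the short scales, and only afterwards diagonalize the low momenta by a Bogoliubov transformation. Their error terms are estimated with a priori bounds on powers of the number of excitations, and these bounds are allowed to grow with $N$. A similar tolerance is essential for us, because at the outset we only know that there are at most $M\simeq N^{1-\kappa}$ excitations, for a small $\kappa>0$.

Where \cite{BCS} uses unitary renormalizations, we use the heat flow. For $t=N^{-\delta}$, the operator $e^{-tH_N}$ builds up all correlations at the scale $N^{-1/2}$, but it hardly moves the low modes. We commute an annihilation operator through $e^{-tH_N}$ with a truncated cluster expansion, and we linearize the result around the condensate. The contributions that would be hard to compute collect in a term without creation and annihilation operators, which is controlled by the choice of the condensate wave function. What remains, in Section \ref{sec:ren}, are Bogoliubov's equations of motion for the low modes, and an identity that determines the high modes. In Section \ref{sec:diag} we diagonalize these equations. This improves $M$ to $C(1+tM)$, so that finitely many repetitions give \eqref{main2}. In Section \ref{sec:proof} we use the same equations to construct ladder operators and to show that they have only one vacuum. This gives \eqref{main1}.

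Several tools are borrowed. Expansions of $e^{-tH}$ in clusters of particles go back to Lee and Yang \cite{LY} and Ginibre \cite{Gi}, and we use the interpolation of Brydges and Federbush \cite{BF}. Bounding reduced densities with the Feynman--Kac formula is an idea of Lieb and Seiringer \cite{LS}. It was applied to \eqref{HN} in \cite{NRT1}, and the rank-one perturbation of $h$ used below also appears in \cite{NRT3}. Working with annihilation operators in place of unitary conjugations is in the spirit of \cite{Br1}.

\section{Fock Space and A Priori Bounds}\label{sec:fock}

We always take $N$ large. Constants in $\lesssim$ and $\cO(\cdot)$ may depend on everything that is fixed independently of $N$. We set $\eps=N^{-1/2}$ and $w(x)=(1+x^2)^{-2}$. We fix $R$ such that $V_N$ vanishes unless all three distances are at most $R\eps$, and $\lambda_0\in(0,1]$ such that $D\ge\lambda_0$ on $\{\ph_0\}^\perp$. For $\Theta\in L^2(\bR^{3m})$ and $\bx\in\bR^{3k}$, we write $\Theta(\bx)\in L^2(\bR^{3(m-k)})$ for the function of the remaining variables.

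For $m\le N$, let $H_m$ be the operator \eqref{HN} for $m$ particles, with $V_N$ unchanged, and let $E_m$ be its ground state energy. Given a real normalized $\ph\in L^2(\bR^3)$ and $\lambda\in[0,1]$, we define
\[
p=|\ph\ra\la\ph|,\quad q=1-p,\quad \cN_+=\cN_+^\ph=\sum_iq_i,\quad \wt h=h+\lambda p,\quad \wt H_m=H_m+\lambda(m-\cN_+).
\]
Thus $\wt H_m$ is $H_m$ with $\wt h$ in place of $h$. Its bosonic ground state energy is $\wt E_m$. A product trial state gives $0\le\wt E_m\lesssim m$.

Let $\cF_+$ be the bosonic Fock space over $\{\ph\}^\perp$, with vacuum $\Omega$. As in \cite{LNSS}, we identify $L^2_s(\bR^{3m})$ with the subspace $\{\cN_+\le m\}$ of $\cF_+$, by writing $\Theta=\sum_r\ph^{\otimes(m-r)}\otimes_s\Theta^{(r)}$. The annihilation operator of $\ph$ then becomes $\sqrt{m-\cN_+}$. On $\cF_+$ we write $a(g)=a(qg)=\int\bar g(x)a_x\,dx$, so that $[a_x,a_y^*]=q(x,y)$. For a kernel $\beta$, we regard $a\Theta=(a_x\Theta)_x$ and $\beta a^*\Theta=\int\beta(\cdot,y)a_y^*\Theta\,dy$ as elements of $L^2(\bR^3)\otimes\cF_+$. They satisfy
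\be\label{abounds}
\|a\Theta\|=\|\cN_+^{1/2}\Theta\|,\qquad\|\beta a^*\Theta\|\le\|\beta\|\|\cN_+^{1/2}\Theta\|+\|\beta\|_{\rm HS}\|\Theta\|.
\ee

Expand $e^{-s\wt h}$ in a Dyson series in $\lambda p$, and apply the Feynman--Kac formula to each factor $e^{-s'h}$. This writes $e^{-s\wt h}(x,x')$ as the mass of a signed measure $\fm_{x,x'}$ on piecewise continuous paths from $x$ to $x'$. Replacing $-\lambda\ph(x)\ph(y)$ by $\lambda|\ph(x)||\ph(y)|$, we get a positive Markovian measure $\bar\fm_{x,x'}\ge|\fm_{x,x'}|$, with transition kernel
\[
G_s=\exp\big[-s\big(h-\lambda|\ph|\otimes|\ph|\big)\big].
\]
The kernel of $e^{-s\wt H_m}$ is the integral of $\exp(-\sum\int_0^sV_N)$ with respect to $\fm^{\otimes m}$. Fix the paths of the first $k$ particles. Integrating over the other paths gives the propagator of $\wt H_{m-k}$ plus a time-dependent potential, which is non-negative and symmetric. On symmetric functions this propagator has norm at most $e^{-s\wt E_{m-k}}$. Hence
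\be\label{FK}
\big\|(e^{-s\wt H_m}\Theta)(\bx)\big\|\le e^{-s\wt E_{m-k}}\int G_s^{\otimes k}(\bx,\bx')\|\Theta(\bx')\|\,d\bx'.
\ee

\begin{lemma}\label{lem:mu}
We have $0\le\wt E_m-\wt E_{m-1}\le C$ for $1\le m\le N$, uniformly in $\ph$ and $\lambda$.
\end{lemma}
\begin{proof}
Set $\mu_m=\wt E_m-\wt E_{m-1}$. Dropping one particle gives $\mu_m\ge0$. For $m\le3$ the upper bound follows from $\wt E_m\lesssim m$. Let $3\le m<N$, let $\Psi$ be a normalized ground state of $\wt H_m$, and let $u(y,z)=\|\Psi(y,z)\|$. Let $\mathsf a$ annihilate a fixed normalized $g\in C_c^\infty$ on the Fock space over $L^2(\bR^3)$, and let $\wt H=\bigoplus_m\wt H_m$. By the variational principle and Cauchy--Schwarz,
\[
\begin{split}
\mu_{m+1}(1+\|\mathsf a\Psi\|^2)-\mu_m\|\mathsf a\Psi\|^2&\le\la\Psi,[\mathsf a,[\wt H,\mathsf a^*]]\Psi\ra\\
&\lesssim1+N^2\int V_N(x,y,z)|g(x)|^2u(y,z)^2\lesssim1+\int\sup_zu(y,z)^2dy.
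\end{split}
\]
Let $\bar\mu=\max(1,\mu_1,\dots,\mu_m)$ and $s=1/\bar\mu$. By \eqref{FK}, $u\lesssim G_s^{\otimes2}u$. Duhamel's formula gives
\[
\|G_sv\|_\infty\lesssim s^{-1/4}\|v\|_6+s^{1/4}\|v\|_2\lesssim s^{-1/4}\|v\|_{H^1}.
\]
We use this in $z$, and the $L^2$-boundedness of $G_s$ in $y$. Since $\|\nabla_zu\|_2\le\|\nabla_{x_2}\Psi\|\lesssim1$, we find $\int\sup_zu^2\,dy\lesssim\bar\mu^{1/2}$. Thus $\mu_{m+1}\le\max(\mu_m,C\bar\mu^{1/2})$, and the claim follows by induction.
\end{proof}

From now on $0<s\le1$. Distinguishing whether a Brownian bridge leaves the ball of radius $|x|/2$ around $x$, we obtain
\[
e^{-sh}(x,x)\lesssim s^{-3/2}\big(e^{-cs|x|^\nu}+e^{-cx^2/s}\big)\lesssim s^{-C_0}w(x)^2,\qquad C_0=2+8/\nu.
\]
In particular, if $u\ge0$ is normalized, lies in the form domain of $h$ and satisfies $hu\le Cu$ weakly, then $u\le e^Ce^{-h}u\lesssim w$. This applies to $\ph_0$.

Suppose that $|\ph|\lesssim w$. The Dyson series then gives $G_s(x,y)\le e^{-sh}(x,y)+Csw(x)w(y)$. Therefore
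\be\label{G}
G_s(x,y)\lesssim s^{-C_0}w(x)w(y),\qquad\|G_s(\cdot,y)\|_r\lesssim s^{-\frac32(1-\frac1r)}\quad(1\le r\le\infty).
\ee
With \eqref{FK} and Lemma \ref{lem:mu}, we obtain for normalized $\Theta$ and fixed $k$
\be\label{smooth}
\big\|(e^{-s(\wt H_m-\wt E_m)}\Theta)(x_1,\dots,x_k)\big\|\lesssim s^{-C_0k}\prod_{i=1}^kw(x_i).
\ee
Taking $s=(1+\zeta)^{-1}$, we see that every normalized $\Psi\in\ran\one(\wt H_m-\wt E_m\le\zeta)$ satisfies, uniformly in $\zeta\geq 0$,
\be\label{point}
\|\Psi(x_1,\dots,x_k)\|\lesssim(1+\zeta)^{C_0k}\prod_{i=1}^kw(x_i).
\ee
Such bounds are preserved by $p_i$ and $q_i$. They give a first estimate on condensation, which is proved in Appendix \ref{app:A}.

\begin{prop}\label{prop:start}
There is $\kappa\in(0,1/5]$ such that, if $0\le N-n\lesssim1$, then
\[
H_n-E_n\ge\lambda_0\,\cN_+^{\ph_0}-CN^{1-\kappa}.
\]
\end{prop}

We now fix
\be\label{param}
\delta=\frac{\kappa}{30C_0},\qquad t=N^{-\delta},\qquad K=\lceil2/\delta\rceil,\qquad L=K^2+K.
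\ee
Most of our analysis is carried out under the following assumption.

\medskip
\noindent{\bf Assumption (A).} The number $\lambda\in[0,\lambda_0/2]$ is fixed. The quantities $n$, $M$ and $\ph$ depend on $N$, with $0\le N-n\lesssim1$ and $1\le M\lesssim N^{1-\kappa}$. Moreover:
\begin{enumerate}[a)]
\item $\|\ph-\ph_0\|_2\to0$, $\la\ph,h\ph\ra\lesssim1$ and $|\ph|\lesssim w$.
\item There are $c,C>0$ with $\wt H_m-\wt E_m\ge c\,\cN_+-CM$ for $n-L\le m\le n$.
\item $\ph$ is an eigenfunction of the one-particle density matrix $\gamma_\Gamma$ of a mixture $\Gamma$ of ground states of $\wt H_n$.
\end{enumerate}

\begin{lemma}\label{lem:choice}
Let $n$ and $M$ be in the ranges above. Suppose that $H_{n-L}-E_{n-L}\ge c\,\cN_+^\psi-M$, with $0<c\le\lambda_0$ and real normalized $\psi\to\ph_0$. Then, for each $\lambda\in[0,c/4]$, there are $\ph$ and $\Gamma$ satisfying (A). The function $\ph$ belongs to the largest eigenvalue of $\gamma_\Gamma$, and
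\be\label{improve}
H_n-E_n\ge\lambda\big(\cN_+-\tr\Gamma\cN_+\big).
\ee
\end{lemma}
\begin{proof}
Dropping at most $L$ particles and using Lemma \ref{lem:mu}, we get $H_m-E_m\ge c\,\cN_+^\psi-CM$ for $n-L\le m\le n$. Let $\Gamma$ minimize
\[
\tr\Gamma H_n+\lambda n\|\gamma_\Gamma\|
\]
among real bosonic density matrices, where $\tr\gamma_\Gamma=1$. A minimizer exists because $H_n$ has compact resolvent. The minimum is at most $E_n+\lambda n$, so
\[
\tr\Gamma(H_n-E_n)\le\lambda n(1-\|\gamma_\Gamma\|)\le\lambda\tr\Gamma\cN_+^\psi.
\]
Hence $\tr\Gamma\cN_+^\psi\lesssim M$. The largest eigenvalue of $\gamma_\Gamma$ is therefore simple and exceeds $1/2$. Its real eigenfunction $\ph$, with a suitable sign, satisfies $\|\ph-\psi\|^2\lesssim M/N$. Differentiating the functional along the segment from $\Gamma$ to any other state shows that $\Gamma$ minimizes $\tr\Gamma\wt H_n$. This gives c) and \eqref{improve}. Part b) follows from $\cN_+\le2\cN_+^\psi+CM$ and $\wt E_m\le E_m+\lambda m$.

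Since $p\le2\gamma_\Gamma$, we have $\la\ph,h\ph\ra\lesssim1$ and $|\ph|\le\sqrt2u$, where $u(x)=\gamma_\Gamma(x,x)^{1/2}$. By \eqref{FK} and Lemma \ref{lem:mu}, $u\le e^{Cs}G_su$. Differentiating at $s=0$ gives $hu\le Cu+\lambda|\ph|\le C'u$ weakly. Hence $u\lesssim w$, which proves a).
\end{proof}

Assume (A) from now on. On $\cF_+$ we define
\[
\cL=\wt H_n-\wt E_n,\qquad\Pi_\zeta=\one(\cL\le\zeta),\qquad S_j=e^{-t(\wt H_{n-j}-\wt E_n)},\qquad T=S_0.
\]
Each of these operators is first formed on its $m$-particle space and then extended by zero. By Lemma \ref{lem:mu}, $0\le S_j\le e^{Cjt}$. We also set
\[
\sigma=(M/N)^{1/2},\qquad\bar\sigma=\sigma+N^{-3/10},\qquad\sigma_0=1,\qquad\sigma_i=\sigma\bar\sigma^{i-1}\quad(i\ge1).
\]
Note that $\bar\sigma\lesssim N^{-\kappa/2}\le t^{30}$. The next lemma controls powers of $\cN_+$ by an Agmon-type argument; see \cite{NR} for related bounds in the two-body case.

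\begin{lemma}\label{lem:mom}
For fixed $\zeta$ and $i$, and for $j\le L$,
\[
\|(\cN_+/N)^{i/2}\Pi_\zeta\|\lesssim\sigma_i,\qquad\|(\cN_+/N)^{i/2}S_j\|\lesssim t^{-1/2}\sigma_i.
\]
\end{lemma}
\begin{proof}
For $i=1$ this follows from b). Let $n-L\le m\le n$, $\mathcal H=\wt H_m-\wt E_m$ and $\Pi=\one(\mathcal H\le t^{-2})$. Let $\bar M=C_1M+N^{2/5}$, with $C_1$ large. Since $e^{-1/t}$ decays faster than any power of $N$, it suffices to show that $\|\one(\cN_+\ge2\bar M)\Pi\|$ does so too.

Fix $r$. Let $\chi_0=1$. Choose $\chi_1,\dots,\chi_r$ with values in $[0,1]$, vanishing below $\bar M$ and equal to one above $2\bar M$. We require that $|\chi_i'|\lesssim1/\bar M$ and that $\chi_{i-1}=1$ within distance $3$ of the support of $\chi_i$. We write $\chi_i$ for $\chi_i(\cN_+)$. Let $\Psi\in\ran\Pi$ be normalized and let $\Theta=\chi_{i-1}\Psi$. Inserting $1=p+q$ in the first $k$ variables, we see that $\Theta$ satisfies \eqref{point} with $\zeta=t^{-2}$. We claim that
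\be\label{dc}
|\la\Psi,[\chi_i,[\mathcal H,\chi_i]]\Psi\ra|\lesssim\bar M^{-2}N^{1/6}\la\Theta,(\mathcal H+N)\Theta\ra+N^{-r}.
\ee
Since $\mathcal H$ changes $\cN_+$ by at most $3$, we may replace $\Psi$ by $\Theta$ on the left. In each term of $\mathcal H$ we insert $1=p+q$ for the particles involved. The double commutator then gives a factor $\cO(\bar M^{-2})$ acting on the other particles. We apply Cauchy--Schwarz and write $q=1-p$. It remains to bound the expectation of each term of $\wt H_m$, with some factors $p$ applied to $\Theta$.

The one-body terms, and the interaction terms with zero, two or three factors $p$, are bounded by $C(\mathcal H+N)$. The interaction terms with one factor $p$ contribute at most
\[
CN^{3/2}\la\Theta,W(x_1)\Theta\ra,\qquad W(x)=\sum_{j\ge2}\one(|x-x_j|\le R\eps).
\]
Fix a large $k$. If $x_2,\dots,x_m$ are such that $\|W\|_\infty\le k$, then $\|W\|_{3/2}\lesssim(N\eps^3)^{2/3}=N^{-1/3}$. For these configurations, the Sobolev inequality gives the first term in \eqref{dc}. By \eqref{point}, the other configurations have weight at most $C(Nt^{-4C_0})^{k+1}\eps^{3k}\lesssim N^{(5-k)/4}$. This proves \eqref{dc}.

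Set $X_i=\|\chi_i\Pi\|^2$ and $Y_i=\|\mathcal H^{1/2}\chi_i\Pi\|^2$. For self-adjoint $O$ we have
\be\label{IMS}
\la O\Psi,\mathcal HO\Psi\ra={\rm Re}\,\la O\Psi,O\mathcal H\Psi\ra+\tfrac12\la\Psi,[O,[\mathcal H,O]]\Psi\ra.
\ee
Together with b) and \eqref{dc}, this gives
\[
\tfrac c2\bar MX_i\le Y_i\le t^{-2}X_i+C\bar M^{-2}N^{1/6}(Y_{i-1}+NX_{i-1})+CN^{-r}.
\]
Since $t^{-2}\ll\bar M$ and $N^{7/6}\bar M^{-3}\le N^{-1/30}$, we obtain
\[
Y_i+NX_i\lesssim N^{-1/30}(Y_{i-1}+NX_{i-1})+N^{1-r}.
\]
We iterate, starting from $Y_0+NX_0\lesssim N$. As $r$ is arbitrary, the lemma follows.
\end{proof}

\section{Renormalized Equations of Motion}\label{sec:ren}

The next proposition describes how an annihilation operator is commuted through the heat semigroup. Its proof is given in Appendix \ref{app:B}. We call an $N$-dependent real function \emph{regular} if it is bounded in $L^\infty$ and in the form norm of $h$, uniformly in $N$. The function $\ph$ is regular, and so is every fixed real element of the operator domain ${\rm Dom}(h)\subset L^\infty$.

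\begin{prop}\label{prop:exp}
Assume (A). There are real functions $\eta_k$, real kernels $\alpha_k,\beta_k$ and linear maps $\cC_j$ with the following properties. For fixed $\zeta\ge0$, normalized $\Psi\in\ran\Pi_\zeta$ and $0\le j\le K^2$, we have in $L^2(\bR^3)\otimes\cF_+$
\be\label{exp}
\begin{split}
(\sqrt N\ph+a)S_j\Psi=\;&\sum_{k=1}^K\Big[\sqrt N\eta_kS_{j+k}\Psi+\alpha_kS_{j+k}\,a\Psi+\beta_ka^*S_{j+k}\Psi\Big]\\
&+\cC_j\Psi+\cO(t^2M^{1/2}).
\end{split}
\ee
\begin{enumerate}[i)]
\item We have $\eta_1=e^{-t\wt h}\ph$, $\alpha_1=e^{-t\wt h}$ and $\beta_1=0$. The terms with $k=2$ vanish. The quantity
\[
\|\eta_k\|+\|\alpha_k\|+\|\beta_k\|+\|\beta_k(x,y)\|_{L^2_yL^1_x}
\]
is $\cO(t)$ for $k=3$ and $o(t)$ for $k\ge4$. Moreover, $\|\beta_k\|_{\rm HS}=o(1)$.
\item For regular $g$ we have, in $L^2(\bR^3)$,
\[
\eta_3=-\tfrac12tb\ph^5+o(t),\qquad\alpha_3^*g=-\tfrac32tb\ph^4g+o(t),\qquad\beta_3^*g=-tb\ph^4g+o(t).
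\]
\item We have $\|\cC_j\Psi\|\lesssim1+t^2M^{1/2}$ and $\|p\,\cC_j\Psi\|+\|e^{-th}\cC_j\Psi\|\lesssim t^2M^{1/2}$. For fixed $r$, the component with $\cN_+=r$ satisfies
\[
\|(\cC_0\Psi)^{(r)}\|\lesssim\sum_{k\le K}\|(S_k\Psi)^{(r-2)}\|+o(1).
\]
\end{enumerate}
\end{prop}

{\it Remark:} The term $\cC_j$ is quadratic in creation operators. It accounts for triples of particles at distance $N^{-1/2}$ from each other, and it is not small. By iii), it acts only on high modes.

\medskip

Next we remove the terms of order $\sqrt N$ from \eqref{exp}.

\begin{prop}\label{prop:ren}
Assume (A). There are a number $z=1+t(\mu_0+\lambda)+o(t)$ and a linear map $\cW$ with the following properties. Let $\beta=\sum_kz^k\beta_k$, and let $\Psi$ be as in Proposition \ref{prop:exp}. Then
\begin{align}
S_k\Psi&=z^kT\Psi+\cO(t^{1/2}\sigma)\qquad(k\le K),\label{shift}\\
aT\Psi&=\sum_{k=1}^Kq\alpha_kS_k\,a\Psi+q\beta a^*T\Psi+\cW\Psi+\cO(t^{3/2}M^{1/2}),\label{ren}
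\end{align}
and
\be\label{W}
\|\cW\Psi\|\lesssim1+t^{3/2}M^{1/2},\qquad\|e^{-th}\cW\Psi\|\lesssim t^{3/2}M^{1/2}.
\ee
If $M\lesssim1$, then for fixed $r$
\be\label{Wr}
\|(\cW\Psi)^{(r)}\|\lesssim\|\Psi^{(r)}\|+\|\Psi^{(r-2)}\|+o(1).
\ee
\end{prop}
\begin{proof}
For a ground state $\Psi$ and $j=0$, equation \eqref{exp} divided by $\sqrt N$ gives $\ph\otimes\Psi=\eta_1\otimes S_1\Psi+\cO(t)$. Hence $\|S_1\Psi\|\ge1/2$. Applying $q$, we get
\be\label{qeta}
\|qe^{-t\wt h}\ph\|\lesssim t.
\ee
Let $y_k=\la\ph,\eta_k\ra$. Then $y_1=1+\cO(t)$ by a), and $y_k=\cO(t)$ for $k\ge2$. So there is a real $z=1+\cO(t)$ with $\sum_ky_kz^k=1$. We take the $\ph$-component of \eqref{exp}. With \eqref{qeta} and Lemma \ref{lem:mom}, we find
\[
S_j\Psi=\sum_ky_kS_{j+k}\Psi+\cO(t^{1/2}\sigma).
\]
In terms of $\Phi_j=z^{-j}S_j\Psi$, this says that $\sum_ky_kz^k(\Phi_j-\Phi_{j+k})=\cO(t^{1/2}\sigma)$. Therefore
\[
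\|\Phi_j-\Phi_{j+1}\|\lesssim t^{1/2}\sigma+t\max_{0\le i<K}\|\Phi_{j+i}-\Phi_{j+i+1}\|\qquad(j\le K^2).
\]
Starting from $j<K$, we apply this inequality $K$ times. Since $t^K\le N^{-2}$, we obtain \eqref{shift}.

Now apply $q$ to \eqref{exp} with $j=0$. In the terms containing $\eta_k$ or $\beta_k$, we replace $S_k\Psi$ by $z^kT\Psi$. The error is $\cO(t^{3/2}M^{1/2})$, by $\|q\eta_k\|\lesssim t$ and by \eqref{abounds} with $\cN_+\le N$. This gives \eqref{ren}, with
\[
\cW\Psi=\eta\otimes T\Psi+\cC_0\Psi,\qquad\eta=\sqrt N\Big(\sum_kz^k\eta_k-\ph\Big).
\]
To estimate $\eta$, we use c). It says that $\tr\Gamma\sqrt{1-\cN_+/n}\,a_x=0$. By Lemma \ref{lem:mom}, it follows that $\|\tr\Gamma a_x\|_{L^2_x}\lesssim\sigma M^{1/2}$. For a ground state $\Psi$, take the inner product of \eqref{ren} with $\Psi$ in $\cF_+$. Move $S_k$ to the left, use \eqref{shift}, and average over $\Gamma$. All terms linear in $a$ and $a^*$ are then $\cO(\sigma M^{1/2})$, and so
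\[
\eta=-\tr\Gamma\cC_0+\cO(t^{3/2}M^{1/2}).
\]
Now \eqref{W} and \eqref{Wr} follow from Proposition \ref{prop:exp} iii), \eqref{shift} and $T\Psi=\Psi+\cO(t)$.

In particular, $\sum_kz^k\eta_k=\ph+o(t)$. We take the inner product with $\ph_0$, and we use $e^{-t\wt h}\ph_0=\ph_0-t(h+\lambda)\ph_0+o(t)$. This gives
\[
\frac{z-1}t\to\la\ph_0,h\ph_0\ra+\lambda+\frac b2\int\ph_0^6=\mu_0+\lambda.\qedhere
\]
\end{proof}

We draw two consequences from \eqref{ren}. The first concerns the low modes. Let $q_0=1-|\ph_0\ra\la\ph_0|$. On $\{\ph_0\}^\perp$ we define $D_\lambda=D-\lambda>0$ and $B=b\,q_0\ph_0^4q_0$.

\begin{lemma}\label{lem:low}
Assume (A). Let $g\in{\rm Dom}(h)$ be real and orthogonal to $\ph_0$. There are real $N$-dependent functions $g'\to(D_\lambda+B)g$ and $g''\to Bg$, converging in $L^2$, such that for fixed $\zeta$
\[
\big\|\Pi_\zeta\big([a(g),\cL]-a(g')-a^*(g'')\big)\Pi_\zeta\big\|\lesssim(tM)^{1/2}+o(1).
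\]
\end{lemma}
\begin{proof}
Set
\[
g'=t^{-1}q\Big(g-\sum_kz^k\alpha_k^*qg\Big),\qquad g''=-t^{-1}q\beta^*qg.
\]
Since $\la\ph,g\ra\to0$, the bound \eqref{qeta} gives $qe^{-t\wt h}qg=qg-tqhg+o(t)$. With Proposition \ref{prop:exp} i), ii) and the expansion of $z$, we obtain
\[
g'\to q_0\big(h-\mu_0-\lambda+\tfrac32b\ph_0^4\big)g=(D_\lambda+B)g,\qquad g''\to Bg.
\]
Take the inner product of \eqref{ren} with $g\otimes\Phi$, where $\Phi\in\ran\Pi_\zeta$ is normalized, and apply \eqref{shift} to $\Phi$. For the term with $\cW$, we use \eqref{W} and $g=e^{-th}(2-e^{-th})g+o(t)$. We get
\[
\big\la\Phi,\big[a(g)T-Ta(g-tg')+ta^*(g'')T\big]\Psi\big\ra=\cO(t^{3/2}M^{1/2})+o(t).
\]
It remains to insert $T\Pi_\zeta=\Pi_\zeta(1-t\cL+\cO(t^2))$ and to divide by $t$.
\end{proof}

The second consequence concerns the high modes. We set
\[
\fn_\zeta=\|(\cN_++1)^{1/2}\Pi_\zeta\|\lesssim M^{1/2}.
\]

\begin{lemma}\label{lem:high}
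Assume (A) and fix $\zeta\ge0$. For every sufficiently large fixed $\Lambda$,
\[
\|\one(h>\Lambda)(a-\cW)\Pi_\zeta\|\le C\Lambda^{-1/4}\fn_\zeta+C(tM)^{1/2}+o(1),
\]
with $C$ independent of $\Lambda$.
\end{lemma}
\begin{proof}
By \eqref{qeta}, $q\alpha_1q=e^{-th}q+\cO(t)$. Also $\|p\beta\|_{\rm HS}\lesssim t$. Thus \eqref{ren} gives
\[
(1-e^{-th}S_1)\,a\Psi=\beta a^*T\Psi+\cW\Psi+\cO(t\fn_\zeta+t^{3/2}M^{1/2}).
\]
The operators $h$ and $S_1$ commute, and $0\le S_1\le e^{Ct}$. On the range of $\one(h>\Lambda)$, the operator on the left therefore has an inverse $Q$, with
\[
0\le Q\lesssim F(h),\qquad F(h)=\frac{\one(h>\Lambda)}{\min(th,1)}\le\frac1{t\Lambda}.
\]
Since $Q=1+Qe^{-th}S_1$, \eqref{W} allows us to replace $Q\cW\Psi$ by $\cW\Psi$, with an error $\cO((tM)^{1/2})$. For $r\ge1$ we have
\[
\|\one(h\le2r)\beta\|_{\rm HS}\lesssim\|e^{-h/r}\|_{L^1\to L^2}\|\beta\|_{L^2_yL^1_x}\lesssim r^{3/4}t.
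\]
Summing over dyadic $r$ between $\Lambda$ and $1/t$ gives $\|F(h)\beta\|_{\rm HS}\lesssim\Lambda^{-1/4}+\|\beta\|_{\rm HS}$. Moreover, $\|F(h)\beta\|\lesssim1/\Lambda$. The lemma follows from \eqref{abounds}.
\end{proof}

\section{Diagonalization of the Equations of Motion}\label{sec:diag}

On $\{\ph_0\}^\perp$, let $\mathsf E=(D_\lambda^{1/2}(D_\lambda+2B)D_\lambda^{1/2})^{1/2}$. Let $\chi_i$ be a real orthonormal basis of eigenfunctions of $\mathsf E$, with eigenvalues $e_i\to\infty$. For $\lambda=0$ these are the numbers in Theorem \ref{thm}. Since $D_\lambda\le\mathsf E\lesssim D_\lambda$, the operator $Z=D_\lambda^{-1/2}\mathsf E^{1/2}$ is bounded with bounded inverse. Define $u_i,v_i$ by
\[
u_i+v_i=Z\chi_i,\qquad u_i-v_i=(Z^*)^{-1}\chi_i.
\]
The eigenvalue equation shows that $u_i,v_i\in{\rm Dom}(h)$, and that
\be\label{BdG}
(D_\lambda+B)u_i-Bv_i=e_iu_i,\qquad Bu_i-(D_\lambda+B)v_i=e_iv_i.
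\ee
Each of the families $(u_i+v_i)$, $(u_i-v_i)$ and $(u_i)$ has dense span in $\{\ph_0\}^\perp$. For the last one, note that $2u_i=(Z^*)^{-1}(Z^*Z+1)\chi_i$. The operators
\[
c_i=a(u_i)+a^*(v_i)
\]
satisfy $[c_i,c_j^*]=\delta_{ij}+o(1)$ and $[c_i,c_j]=o(1)$, where the errors are numbers. Lemma \ref{lem:low}, its adjoint and \eqref{BdG} give
\be\label{ladder}
\big\|\Pi_\zeta\big([c_i,\cL]-e_ic_i-a(r_i)-a^*(r_i')\big)\Pi_\zeta\big\|\lesssim(tM)^{1/2}+o(1),
\ee
with $\|r_i\|+\|r_i'\|\to0$ as $N\to\infty$. We also need to know that $c_i$ and $c_i^*$ do not produce states of high energy.

\begin{lemma}\label{lem:tight}
Assume (A). Fix $\zeta\ge0$ and a real $g\in{\rm Dom}(h)$. For $a^\sharp\in\{a,a^*\}$, and uniformly in $\zeta'\ge1$,
\[
\|(1-\Pi_{\zeta'})a^\sharp(g)\Pi_\zeta\|\lesssim\frac{1+\zeta^{1/2}\fn_\zeta}{\sqrt{\zeta'}}+(tM)^{1/2}.
\]
\end{lemma}
\begin{proof}
For $\theta\in\{1,{\rm i}\}$, let $o=\theta|\ph\ra\la qg|+{\rm h.c.}$ and $O=N^{-1/2}\sum_{j=1}^no_j$. On $\cF_+$ we have $O=\theta\sqrt{(n-\cN_+)/N}\,a(g)+{\rm h.c.}$ By Lemma \ref{lem:mom}, on $\ran\Pi_\zeta$ it differs from $\theta a(g)+{\rm h.c.}$ by $\cO(\bar\sigma^2M^{1/2})$. By \eqref{IMS}, it suffices to show that $|\la\Psi,[O,[\cL,O]]\Psi\ra|\lesssim1$ for normalized $\Psi\in\ran\Pi_\zeta$.

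The one-body part is $\cO(1)$, because $o$ is bounded on the form domain of $h$ and $\la\Psi,h_{x_1}\Psi\ra\lesssim1$. The interaction part is bounded by a sum of terms $CN^2\la\Theta,V_N(x_1,x_2,x_3)\Theta\ra$, where $\Theta=(o_1+o_2+o_3)^r\Psi$ and $r\le2$. By \eqref{point}, $\|\Theta(x_1,x_2,x_3)\|\lesssim\prod_{i\le3}(w+|g|)(x_i)$. So these terms are $\cO(1)$ too.
\end{proof}

We can now improve the bound on the number of excitations.

\begin{prop}\label{prop:boot}
Assume (A). Then $\fn_0^2\lesssim1+tM$.
\end{prop}
\begin{proof}
We have $\Pi_1([c_i,\cL]-e_ic_i)\Pi_0=-(\cL+e_i)\Pi_1c_i\Pi_0$ and $\cL\ge0$. So \eqref{ladder} bounds $\Pi_1c_i\Pi_0$, while Lemma \ref{lem:tight} bounds $(1-\Pi_1)c_i\Pi_0$. Using also the commutation relations, we find
\[
\|c_i\Pi_0\|+\|c_i^*\Pi_0\|\le C_i\big(1+(tM)^{1/2}\big)+o(1)\fn_0.
\]
Let $g\in L^2$ be real and let $\vartheta>0$. Write $2a(g)=[a(g)+a^*(g)]+[a(g)-a^*(g)]$. In the first bracket we approximate $q_0g$ by a finite real combination of the $u_i+v_i$, and in the second by one of the $u_i-v_i$. These give combinations of $c_i+c_i^*$ and of $c_i-c_i^*$. Since $q\ph_0\to0$, we obtain for large $N$
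\be\label{lowbd}
\|a(g)\Pi_0\|\le C_{g,\vartheta}\big(1+(tM)^{1/2}\big)+\vartheta\fn_0.
\ee
By Lemma \ref{lem:high} and \eqref{W}, we can fix $\Lambda$ such that
\[
\|\one(h>\Lambda)a\Pi_0\|\le\tfrac14\fn_0+C\big(1+(tM)^{1/2}\big).
\]
We apply \eqref{lowbd}, with $\vartheta$ small, to the finitely many eigenfunctions of $h$ with eigenvalue at most $\Lambda$. This gives the same bound for $\one(h\le\Lambda)a\Pi_0$. Since $\fn_0\le1+\|a\Pi_0\|$, the claim follows.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

We start with \eqref{main2}. Let $I=\lceil1/\delta\rceil$ and $n_r=N-(I+1-r)L$. We claim that, for $r=0,\dots,I$, there are real normalized $\psi_r\to\ph_0$ such that
\be\label{ind}
H_{n_r}-E_{n_r}\ge4^{-r}\lambda_0\,\cN_+^{\psi_r}-M_r,\qquad1\le M_r\lesssim1+t^rN^{1-\kappa}.
\ee
For $r=0$ this is Proposition \ref{prop:start}. Suppose it holds for some $r<I$. Then Lemma \ref{lem:choice} gives (A), with $n=n_{r+1}$, $M=M_r$ and $\lambda=4^{-r-1}\lambda_0$. Proposition \ref{prop:boot} gives $\tr\Gamma\cN_+\lesssim1+tM_r$, and \eqref{improve} gives \eqref{ind} for $r+1$.

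Now $M_I\lesssim1$. We apply Lemma \ref{lem:choice} once more, with $\lambda=0$. The ground state of $H_N$ is unique and positive, so (A) holds with
\[
n=N,\qquad\lambda=0,\qquad M\lesssim1,\qquad\ph=\ph_N.
\]
Parts a) and b) give $\ph_N\to\ph_0$ and \eqref{main2}. We keep this choice for the rest of the section. Thus $\cL=H_N-E_N$ and $\fn_\zeta\lesssim1$.

Next we construct ladder operators. For fixed $\zeta'$, \eqref{ladder} now gives $\|\Pi_{\zeta'}([c_i,\cL]-e_ic_i)\Pi_{\zeta'}\|\to0$. Hence $X=\one(\zeta-e_i/2<\cL\le\zeta')c_i\Pi_\zeta$, with $\zeta'\geq\zeta$, satisfies $\|(\cL+e_i)X-X\cL\|\to0$. Here $\cL+e_i\ge\zeta+e_i/2$ on the left of $X$, and $\cL\le\zeta$ on its right. Integrating the derivative of $e^{-s(\cL+e_i)}Xe^{s\cL}$ over $s\ge0$, we get $\|X\|\to0$. The same argument applies to $c_i^*$. With Lemma \ref{lem:tight}, and letting $\zeta'\to\infty$ after $N\to\infty$, we obtain
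\be\label{window}
\|(1-\Pi_{\zeta-e_i/2})c_i\Pi_\zeta\|\to0,\qquad\|(1-\Pi_{\zeta+2e_i})c_i^*\Pi_\zeta\|\to0.
\ee

Fix a free ultrafilter on $\mathbb N$, and let $\lim$ denote the limit along it. It suffices to prove \eqref{main1} for every such limit. Let $\cK_\zeta$ be the space of bounded sequences $\Psi=(\Psi_N)$ with $\Psi_N\in\ran\Pi_\zeta$, modulo those with $\lim\|\Psi_N\|=0$. Then $\cK=\bigcup_\zeta\cK_\zeta$ has the inner product $\lim\la\Phi_N,\Psi_N\ra$, and $\cL$ acts on it as a symmetric operator.

By \eqref{window}, the sequences $(c_i\Psi_N)$ and $(c_i^*\Psi_N)$ agree, up to null sequences, with elements of $\cK$. This defines mutually adjoint operators $\mathsf c_i,\mathsf c_i^*$ on $\cK$, with $\mathsf c_i\cK_\zeta\subset\cK_{\zeta-e_i/2}$. Taking limits of matrix elements, we find
\[
[\mathsf c_i,\mathsf c_j^*]=\delta_{ij},\qquad[\mathsf c_i,\mathsf c_j]=0,\qquad[\mathsf c_i,\cL]=e_i\mathsf c_i.
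\]
The sequence $\Psi_{\rm gs}$ of normalized ground states is annihilated by all $\mathsf c_i$.

We claim that the common kernel of the $\mathsf c_i$ is one-dimensional. It suffices to show that $\Psi=0$ whenever $\mathsf c_i\Psi=0$ for all $i$ and $\lim\la\Omega,\Psi_N\ra=0$. We prove by induction that $\lim\|\Psi_N^{(r)}\|=0$ for all $r$. This holds for $r=0$. Suppose it holds up to $r$. Since
\[
(c_i\Psi_N)^{(r)}=a(u_i)\Psi_N^{(r+1)}+a^*(v_i)\Psi_N^{(r-1)},
\]
we get $\lim\|a(u_i)\Psi_N^{(r+1)}\|=0$. The $u_i$ have dense span in $\{\ph_0\}^\perp$, and $q\ph_0\to0$. Hence $\lim\|\one(h\le\Lambda)a\Psi_N^{(r+1)}\|=0$ for every $\Lambda$. On the other hand, Lemma \ref{lem:high} and \eqref{Wr} give
\[
\lim\|\one(h>\Lambda)a\Psi_N^{(r+1)}\|\le C\Lambda^{-1/4}.
\]
Letting $\Lambda\to\infty$ completes the induction. Since $\la\Psi_N,\cN_+\Psi_N\ra$ is bounded, it follows that $\Psi=0$.

For a multi-index $\mathbf n=(n_i)$ with finitely many non-zero entries, write $\mathsf c^{\mathbf n}=\prod_i\mathsf c_i^{n_i}$. The vectors $\Psi_{\mathbf n}=(\mathsf c^{\mathbf n})^*\Psi_{\rm gs}$ are non-zero orthogonal eigenvectors of $\cL$, with eigenvalues $\sum_in_ie_i$. We show that they span $\cK$. Let $\Psi\in\cK_\zeta$. Then $\mathsf c^{\mathbf n}\Psi=0$ if $\sum_in_ie_i>2\zeta$, and this holds for all but finitely many $\mathbf n$. After subtracting a finite combination of the $\Psi_{\mathbf n}$, we may therefore assume that $\Psi$ is orthogonal to all of them. If $\Psi\ne0$, choose a maximal $\mathbf n$ with $\mathsf c^{\mathbf n}\Psi\ne0$. This vector is annihilated by all $\mathsf c_i$ and is orthogonal to $\Psi_{\rm gs}$, which contradicts the claim.

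Thus $\cL$ is diagonalizable on $\cK$, and its eigenvalues, with multiplicity, are the numbers $E^{(j)}_{\rm Bog}$. Using representatives of the first $j$ eigenvectors in the min-max principle, we get
\[
\lim\big(E_N^{(j)}-E_N\big)\le E^{(j)}_{\rm Bog}.
\]
In particular, the limit is finite. The first $j$ eigenvectors of $H_N$ therefore define $j$ orthonormal eigenvectors of $\cL$ in $\cK$, with eigenvalues at most $\lim(E_N^{(j)}-E_N)$. This gives the opposite inequality, and \eqref{main1} follows. \qed

\appendix

\section{Analysis of the Leading Order}\label{app:A}

Here we prove Proposition \ref{prop:start}. Let $f_N=1-\omega_N$ be the function $f(N^{1/2}(x_1-x_2),N^{1/2}(x_1-x_3))$ on $\bR^9$. Then $-\Delta\omega_N=V_Nf_N$ and $\int V_Nf_N\,dx_2dx_3=bN^{-2}$. For $\ell=N^{-1/10}$ we define
\[
\omega_\ell=\int_0^{\ell^2}e^{s\Delta}(V_Nf_N)\,ds,\qquad f_\ell=1-\omega_\ell,\qquad U=e^{\ell^2\Delta}(V_Nf_N).
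\]
Then $0<\inf f\le f_N\le f_\ell\le1$, and
\be\label{fl}
(-\Delta+V_N)f_\ell=U+V_N(f_\ell-f_N).
\ee
Gaussian bounds in the six relative coordinates give $f_\ell-f_N\lesssim(\eps/\ell)^4$ and
\be\label{om}
\begin{gathered}
\int\omega_\ell\,dx_2dx_3\lesssim\ell^2N^{-2},\qquad\int|\nabla\omega_\ell|\,dx_2dx_3\lesssim\ell N^{-2},\\
\omega_N\lesssim\eps^4d^{-4},\qquad|\nabla\omega_N|+|\nabla\omega_\ell|\lesssim\eps^4d^{-5},
\end{gathered}
\ee
where $d=\eps+|x_1-x_2|+|x_1-x_3|$. We use the Jastrow factor $F_m=\prod_ef_\ell(\bx_e)$, where $e$ runs over the three-element subsets of $\{1,\dots,m\}$. Let
\[
\mathcal E=\sum_i\sum_{e\ne e',\ i\in e\cap e'}|\nabla_i\log f_\ell(\bx_e)|\,|\nabla_i\log f_\ell(\bx_{e'})|.
\]
Consider a state whose $k$-particle densities are $\lesssim\prod w(x_i)^2$ for $k\le5$. Separating the cases $|e\cap e'|=1$ and $|e\cap e'|=2$, we get from \eqref{om}
\be\label{E}
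\la\mathcal E\ra\lesssim N^5(\ell N^{-2})^2+N^4\eps^7\lesssim N\ell^2.
\ee

\subsection{Upper bound}

Let $d\pi=\ph_0^2dx$ and $Z_m=\int F_m^2\,d\pi^{\otimes m}$. We have $F_m^2\ge F_{m-1}^2(1-2\sum_{e\ni m}\omega_\ell(\bx_e))$. In each subtracted term we drop all factors $f_\ell$ that involve a particle of $e$. This gives $Z_m\ge Z_{m-1}-C\ell^2Z_{m-3}$. By induction, $Z_m\ge(1-2C\ell^2)Z_{m-1}$.

Hence, for fixed $k$, the normalized state proportional to $F_n\ph_0^{\otimes n}$ has $k$-particle density at most $(1+C\ell^2)\prod\ph_0(x_i)^2$. In particular, its one-particle density is within $\cO(\ell^2)$ of $\ph_0^2$ in $L^1$. Since $D\ph_0=0$, its energy is
\[
\frac1{Z_n}\int\Big[|\nabla F_n|^2+\sum_eV_N(\bx_e)F_n^2+\sum_i\Big(\mu_0-\frac b2\ph_0(x_i)^4\Big)F_n^2\Big]d\pi^{\otimes n}.
\]
The terms of $|\nabla F_n|^2$ with $e\ne e'$ are bounded by \eqref{E}. By \eqref{fl},
\[
\int(|\nabla f_\ell|^2+V_Nf_\ell^2)\,dx_2dx_3\le(b+C\ell^2)N^{-2}.
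\]
Since $\prod_{i\le3}\ph_0(x_i)^2\le\frac13\sum_{i\le3}\ph_0(x_i)^6$, the terms with $e=e'$ and the interaction together contribute at most $\frac{Nb}6\int\ph_0^6+CN\ell^2$. As $e_{\rm GP}=\mu_0-\frac b3\int\ph_0^6$, we obtain
\be\label{up}
E_n\le Ne_{\rm GP}+CN\ell^2.
\ee

\subsection{Lower bound}

Let $\Psi$ be a normalized ground state of $H_n-\lambda_0\cN_+^{\ph_0}$. It satisfies \eqref{point} with $\zeta=0$. Set $\mathbf b_i=\nabla_i\log F_n$. Integration by parts, \eqref{fl} and \eqref{E} give
\[
\la H_n\ra\ge n\|(\nabla_1-\mathbf b_1)\Psi\|^2+\sum_e\la U(\bx_e)\ra-CN\ell^2.
\]
Let $g_\ell$ be the kernel of $e^{\ell^2\Delta}$ on $\bR^3$, and let $U_0(\bx)=bN^{-2}\int\prod_{i\le3}g_\ell(x_i-y)\,dy$. Then $\int|U-U_0|\,dx_2dx_3\lesssim N^{-2}\eps/\ell$. So replacing $U$ by $U_0$ costs $\cO(N\eps/\ell)$. With $\varrho=N^{-1}\sum_ig_\ell(\cdot-x_i)$, convexity gives
\[
\sum_eU_0(\bx_e)\ge\frac{Nb}6\int\varrho^3-C\ell^{-6}\ge\frac{Nb}6\int\big(3\ph_0^4\varrho-2\ph_0^6\big)-C\ell^{-6}.
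\]
Let $W=V_{\rm ext}+\frac b2\ph_0^4$. Since $\|g_\ell*\ph_0^4-\ph_0^4\|_1\lesssim\ell$, we arrive at
\[
\la H_n\ra\ge n\Big[\|(\nabla_1-\mathbf b_1)\Psi\|^2+\la W(x_1)\ra\Big]-\frac{Nb}3\int\ph_0^6-CN\ell.
\]
Let $P=\one(D+\mu_0\le\Lambda)$ act on $x_1$. Its rank is at most $C\tr e^{-h/\Lambda}\lesssim\Lambda^{C_0}$. We expand
\[
\|(\nabla_1-\mathbf b_1)\Psi-\nabla_1P\Psi\|^2+\|W^{1/2}(1-P)\Psi\|^2\ge0.
\]
This shows that the square bracket is at least $\la(D+\mu_0)P\ra-2|\la\nabla_1P\Psi,\mathbf b_1\Psi\ra|$. Since $\la1-P\ra\lesssim1/\Lambda$, the first term is at least $\mu_0+\lambda_0\la q_0\ra-C/\Lambda$.

For the second term, let $k^2=\sum_j|\nabla\phi_j|^2$, where $(\phi_j)$ is an orthonormal basis of $\ran P$. Then $\|k\|_2^2\lesssim\Lambda^{C_0+1}$, and \eqref{point} gives $\|\nabla_1P\Psi(x_1,x_2,x_3)\|\lesssim k(x_1)$. With \eqref{om}, the second term is $\cO(\ell\Lambda^{(C_0+1)/2})$. We choose $\Lambda=\ell^{-1/(C_0+1)}$ and obtain, for some $\kappa>0$,
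\[
\la\Psi,(H_n-\lambda_0\cN_+^{\ph_0})\Psi\ra\ge Ne_{\rm GP}-CN^{1-\kappa}.
\]
Together with \eqref{up}, this proves Proposition \ref{prop:start}. \qed

\section{Analysis of the Heat Semigroup}\label{app:B}

Here we prove Proposition \ref{prop:exp}. We work on the Fock space over $L^2(\bR^3)$, restricted to at most $N$ particles. Let $\psi_x$ be $N^{-1/2}$ times its annihilation operator. We decompose
\[
\psi_x=\ph(x)A+\xi_x,\qquad\xi_x=N^{-1/2}a_x,
\]
so that $A$ corresponds to $\sqrt{(m-\cN_+)/N}$ on $m$ particles. We write $\psi_\bx=\prod_i\psi_{x_i}$, and similarly for $\xi$. On $m$ particles we set $S=e^{-t(\wt H_m-\wt E_n)}$.

Let $\Psi$ and $j$ be as in the proposition, and set $m=n-j$ and $\Theta=A^j\Psi$. By \eqref{point} and Lemma \ref{lem:mom}, for all fixed $k$ and $i$,
\be\label{Theta}
\|\Theta(x_1,\dots,x_k)\|\lesssim w(x_1)\cdots w(x_k),\qquad\|(\cN_+/N)^{i/2}\Theta\|\lesssim\sigma_i.
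\ee

\subsection{Cluster expansion}

We call a three-element set $e\subset\{1,\dots,m\}$ an edge. Given paths $X_1,\dots,X_m$, we set $v_e=\int_0^tV_N(X_e(s))\,ds$. We expand the Feynman--Kac weight $\exp(-\sum_es_ev_e)$, starting from $I=\{1\}$ and with all couplings $s_e=1$.

Call $e$ crossing if it meets both $I$ and $I^c$. Multiply the couplings of all crossing edges by a parameter in $[0,1]$. Write the value at $1$ as the value at $0$ plus the integral of the derivative. At $0$ the exponential factorizes, and we keep this term. The derivative brings down a factor $-s_ev_e$, summed over crossing $e$. In each of these terms we replace $I$ by $I\cup e$. We repeat the step unless the new set has more than $K$ elements. The result is
\be\label{cluster}
e^{-\sum_ev_e}=\sum_{I\ni1,\ |I|\le K}\Upsilon_I\,e^{-\sum_{e\subset I^c}v_e}+\sum_{I\ni1,\ K<|I|\le K+2}\Upsilon_I'.
\ee
The construction is covariant under permutations that fix $1$. The weight $\Upsilon_I$ depends only on the paths in $I$. It equals $1$, $0$ and $e^{-v_I}-1$ for $|I|=1,2,3$ respectively. In general,
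\be\label{conn}
|\Upsilon_I|\lesssim\sum_{\mathcal G}\prod_{e\in\mathcal G}v_e,
\ee
where $\mathcal G$ runs over the connected hypergraphs on $I$.

Each $\Upsilon_I'$ is a sum of boundedly many integrals over parameters in $[0,1]$. Each integrand is a weight on the paths in $I$ satisfying \eqref{conn}, multiplied by $\exp(-\sum s_ev_e)$. For $e\not\subset I$, the coupling $s_e\in[0,1]$ depends only on $e\cap I$, and it equals one if $e\cap I$ is empty. So if we fix the paths in any set containing $I$, the other particles feel an additional potential that is non-negative and symmetric. The argument leading to \eqref{FK} therefore applies to every term in \eqref{cluster}.

We call the paths in $I$ good if, for all $i\ne i'$ in $I$,
\be\label{good}
N\int_0^t\one\big(|X_i(s)-X_{i'}(s)|\le R\eps\big)ds\le(\log N)^2.
\ee
By \eqref{G}, for any starting points, the $\bar\fm$-integral of the left side is at most
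\[
CN\int_0^t\min(1,\eps^3s^{-3/2})\,ds\lesssim1.
\]
By the Markov property, its $r$-th moment is at most $r!\,C^{r+1}$. Hence the paths that are not good have mass $\lesssim e^{-c(\log N)^2}$. The same is true if we fix the end points in place of the starting points. Since $v_e\lesssim N$, the Schur test shows that these paths contribute less than any power of $N^{-1}$ to $\|S\Theta\|$. We therefore restrict each term of \eqref{cluster} to good paths in $I$.

For $I=\{1,\dots,k\}$ we define the kernels
\[
u_k(\bx,\bx')=\frac{N^{k-1}}{(k-1)!}\int_{\rm good}\Upsilon_I\,d\fm^{\otimes k}_{\bx,\bx'},\qquad
\cR_k(\bx,\bx')=N^{k-1}\int_{\rm good}\sum_{\mathcal G}\prod_{e\in\mathcal G}v_e\,d\bar\fm^{\otimes k}_{\bx,\bx'}.
\]
Then $|u_k|\lesssim\cR_k$. Summing over the $\binom{m-1}{k-1}$ choices of $I$, we obtain
\be\label{pull}
\psi_xS\Theta=\sum_{k=1}^K\int u_k(x,\by,\bx')\,\psi_\by^*\,S\,\psi_{\bx'}\Theta\,d\by\,d\bx'+{\rm Rem}(x),
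\ee
with $\by\in\bR^{3(k-1)}$ and $\bx'\in\bR^{3k}$. The term ${\rm Rem}$ contains the contributions of the $\Upsilon_I'$ and of the discarded paths.

\subsection{Bounds on clusters}

Assign exponents $r_i,r_i'\in[1,2]$ to the variables $x_i,x_i'$. Let $\|\cdot\|_*$ be the iterated Lebesgue norm in which the variables with smaller exponents are integrated first. By Minkowski's inequality, this is the smallest of the iterated norms with these exponents. We set
\[
J_i(s)=(s+\eps^2)^{-\frac32(1-1/r_i)}(t-s+\eps^2)^{-\frac32(1-1/r_i')}.
\]

\begin{lemma}\label{lem:tree}
Let $3\le k\le K+2$. For every root $o\in\{1,\dots,k\}$ and every function $\vartheta(x_o,x_o')\ge0$,
\[
\|\vartheta\cR_k\|_*\lesssim(\log N)^{C}\,\|\vartheta G_t\|_*\prod_{i\ne o}\|J_i\|_{L^2(0,t)}.
\]
For $k=3$ the factor $(\log N)^C$ can be omitted.
\end{lemma}
\begin{proof}
For a ball $\mathcal B$ of radius $R\eps$, we have
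\be\label{ball}
\big\|\bar\fm_{x_i,x_i'}(X(s)\in\mathcal B)\big\|_*=\Big\|\int_{\mathcal B}G_s(x_i,y)G_{t-s}(y,x_i')\,dy\Big\|_*\lesssim\eps^3J_i(s).
\ee
If $s$ and $t-s$ both exceed $\eps^2$, this follows from \eqref{G}. If $s\le\eps^2$, we first take the norm in $x_i'$ and then use $\|G_s\one_{\mathcal B}\|_{r_i}\lesssim\eps^{3/r_i}$. The case $t-s\le\eps^2$ is symmetric.

Explore $\mathcal G$ from $o$, each time choosing an edge that contains both old and new vertices. Every unused edge is bounded by $v_e\lesssim(\log N)^2$. We remove the chosen edges in reverse order. At each step, Minkowski's inequality lets us take the norm in the variables of the new vertices while the old paths are fixed. By \eqref{ball}, an edge with two new vertices $i,i'$ gives at most
\be\label{two}
CN^2\cdot N\eps^6\int_0^tJ_iJ_{i'}=C\int_0^tJ_iJ_{i'}\le C\|J_i\|_2\|J_{i'}\|_2.
\ee
Here we included one factor $N$ from the definition of $\cR_k$ for each new vertex. For an edge with one new vertex $i$, we use \eqref{good} for the two old vertices. It gives at most
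\be\label{oneedge}
CN\eps^3(\log N)^2\sup J_i=C(\log N)^2\eps\sup J_i\lesssim(\log N)^2\|J_i\|_2,
\ee
since $J_i$ changes by a bounded factor on intervals of length $\eps^2$. In the end only the path of the root is left, and it gives $G_t$. For $k=3$ there is a single edge, with two new vertices.
\end{proof}

We will use the following bounds, which hold up to constants:
\be\label{table}
\begin{array}{c|ccccc}
(r_i,r_i')&(1,1)&(2,1)&(1,\frac32)&(\frac32,\frac32)&(2,\frac32)\\ \hline
\|J_i\|_2&t^{1/2}&N^{1/4}&\log N&t^{-1/2}\log N&t^{-1/2}N^{1/4}
\end{array}
\ee
For the root, \eqref{G} gives $\|G_t\|_*\lesssim t^{-C_0}$ for all exponents. For the exponents $(2,1)$ it also gives $\|w(x_o')G_t\|_*\lesssim1$.

We can now bound the remainder. Let $R_I$ be the contribution of $\Upsilon_I'$ to $S\Theta$, and let $\bar\cR_k(\bx)=\int\cR_k(\bx,\bx')w(x_1')\,d\bx'$. For $|I|=|I'|=k$, we fix the paths in $I\cup I'$. By \eqref{Theta},
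\[
\|R_I(\bx_{I\cup I'})\|\lesssim N^{1-k}\bar\cR_k(\bx_I).
\]
There are at most $CN^{2(k-1)-i}$ pairs $I,I'$ with $|I\cap I'|=i+1$. Their total contribution to $\|\sum_IR_I\|^2$ is therefore at most $CN^{-i}\|\bar\cR_k\|_*^2$. In this norm, $x_1$ and $i$ further variables have exponent $2$, and the others have exponent $1$. By Lemma \ref{lem:tree}, the contribution is at most $(\log N)^CN^{-i/2}t^{k-1-i}\le(\log N)^Ct^K$. Hence
\be\label{rem}
\|{\rm Rem}\|\lesssim(\log N)^CN^{-1}\lesssim t^2\sigma.
\ee

\subsection{Analysis of the linear terms}

In \eqref{pull} we insert $\psi_y^*=\ph(y)A^*+\xi_y^*$, and we let $l$ be the number of factors $\xi^*$. We also write
\[
\psi_{\bx'}\Theta=\Theta_0(\bx')+\Theta_1(\bx')+\Theta_2(\bx').
\]
Here $\Theta_0$ contains no factor $\xi$, $\Theta_1$ collects the terms with exactly one, and $\Theta_2$ collects the rest. This splits the sum in \eqref{pull} into terms of type $(l,d)$, with $d\in\{0,1,2\}$.

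The types $(0,0)$, $(0,1)$ and $(1,0)$ give
\be\label{lin}
\eta_k(A^*)^{k-1}SA^k\Theta+\alpha_k(A^*)^{k-1}SA^{k-1}\xi\Theta+\beta_k\xi^*(A^*)^{k-2}SA^k\Theta.
\ee
Here $\eta_k(x)$ is obtained by integrating $u_k$ against $\ph$ in all variables except $x$. For $\alpha_k$ we also leave one variable of $\bx'$ free, and for $\beta_k$ one variable of $\by$. In both cases we sum over the choices of this variable.

\begin{proof}[Proof of Proposition \ref{prop:exp} i)]
The statements for $k=1,2$ are clear. Let $k\ge3$. Lemma \ref{lem:tree}, with all exponents equal to $1$, shows that $\int\cR_k|g|^2\lesssim(\log N)^Ct^{(k-1)/2}\|g\|_2^2$, where $g$ is evaluated at any one of the $2k$ variables. There is no logarithm for $k=3$. By Cauchy--Schwarz, this bounds $\|\eta_k\|$, $\|\alpha_k\|$ and $\|\beta_k\|$. For $\|\beta_k\|_{L^2_yL^1_x}$ we choose the vertex of $y$ as the root, with exponents $(2,1)$.

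For $\|\beta_k\|_{\rm HS}$, the vertices $1$ and $2$ have exponents $(2,1)$, and the others have $(1,1)$. We repeat the proof of Lemma \ref{lem:tree} with root $1$, omitting logarithms. Let $e$ be the edge that adds the vertex $2$. If $e$ adds two vertices, its factor \eqref{two} is $\int J_2\lesssim t^{1/4}$. Otherwise we split the time integral $v_e$ at $s=\eps$. For $s\ge\eps$, the factor \eqref{oneedge} becomes $\eps\cdot\eps^{-3/4}=N^{-1/8}$. For $s\le\eps$, we explore $\mathcal G$ from the root $2$, starting with $e$. If $1\in e$, the factor of $e$ is $\eps^{1/4}=N^{-1/8}$. If $1\notin e$, it is $\eps$, and the vertex $1$ later contributes $N^{1/4}$. In all cases, $\|\beta_k\|_{\rm HS}\lesssim(\log N)^Ct^{1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp} ii)]
On $L^2(\bR^9)$, let $H^0=\sum_{i\le3}\wt h_{x_i}$ and $H=H^0+V_N$. Up to the negligible discarded paths, $u_3=\frac12N^2(e^{-tH}-e^{-tH^0})$. This operator is self-adjoint and commutes with permutations. It therefore suffices to show that, for regular $g_1,\dots,g_5$ and real normalized $g$,
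\be\label{scat}
\frac{N^2}t\big\la g\otimes g_4\otimes g_5,(e^{-tH^0}-e^{-tH})\,g_1\otimes g_2\otimes g_3\big\ra=b\int g\,g_1\cdots g_5+\cO(t^{1/2}).
\ee
Let $\Phi_s=e^{-sH^0}(g_1\otimes g_2\otimes g_3)$ and $\Phi_s'=e^{-(t-s)H^0}(g\otimes g_4\otimes g_5)$. By Duhamel's formula, the left side of \eqref{scat} equals
\be\label{duh}
\frac{N^2}t\int_0^t\la\Phi_s',V_Ne^{-sH}\Phi_0\ra\,ds.
\ee
The functions $e^{-s\wt h}g_i$ are regular, uniformly in $s\le t$. Set $\Xi_s=e^{-sH}\Phi_0-f_N\Phi_s$. By the scattering equation,
\[
\Xi_0=\omega_N\Phi_0,\qquad(\partial_s+H)\Xi_s=-2\nabla\omega_N\cdot\nabla\Phi_s+\lambda\sum_{i\le3}[p_i,\omega_N]\Phi_s.
\]
By \eqref{om}, these two functions have norms $\cO(\eps^3)$ and $\cO(\eps^2)$. The energy estimate for this equation gives
\[
\sup_{s\le t}\|\Xi_s\|^2+\int_0^t\la\Xi_s,V_N\Xi_s\ra\,ds\lesssim\eps^6+t^2\eps^4\lesssim t^2N^{-2}.
\]
We also have $\la\Phi_s',V_N\Phi_s'\ra\lesssim N^{-2}$. By Cauchy--Schwarz, we may thus replace $e^{-sH}\Phi_0$ by $f_N\Phi_s$ in \eqref{duh}, with an error $\cO(t^{1/2})$.

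The factors that depend on $x_2$ and $x_3$ are bounded in $H^1\cap L^\infty$. So we may replace $N^2V_Nf_N$ by $b\,\delta(x_1-x_2)\delta(x_1-x_3)$, with an error $\cO(\eps)$. Finally, we move $e^{-(t-s)\wt h}$ from $g$ to the product of the other five functions, which is regular. On regular functions, $e^{-s\wt h}-1$ is $\cO(t^{1/2})$ in $L^2$. This proves \eqref{scat}.
\end{proof}

\subsection{Analysis of the nonlinear terms}

Consider a term of type $(l,d)$ with $l+d\ge2$. We move the factors $A^*$ to the left; their norms are at most one. What remains has the form
\[
\int\xi_\by^*\,\Xi(x,\by)\,d\by,\qquad\Xi(x,\by)=\int u_k(x,\by,\wt\by,\bx')\,\ph^{\otimes(k-1-l)}(\wt\by)\,S\Theta_d(\bx')\,d\wt\by\,d\bx',
\]
with $\by\in\bR^{3l}$. We compute its squared norm by normal ordering, using $[\xi_y,\xi_z^*]=N^{-1}q(y,z)$. Consider a term with $r$ contractions, and let $i=l-r$. Up to a permutation of the variables, it equals
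\[
N^{-r}\int q^{\otimes r}(\by_c,\bz_c)\,\big\la\xi_{\bz}\Xi(x,\by_c,\by),\ \xi_{\by}\Xi(x,\bz_c,\bz)\big\ra,
\]
where $\by_c,\bz_c\in\bR^{3r}$, $\by,\bz\in\bR^{3i}$, and all variables are integrated. The kernel $|q(y,z)|$ defines a bounded operator on $L^2$. We apply H\"older's inequality in $\by$ and $\bz$, and then Minkowski's inequality. The term is bounded by a constant times the square of
\be\label{wick}
N^{-r/2}\Big\|\,\|\xi_\bz\Xi(x,\by_c,\by)\|\,\Big\|_{L^2_{x,\by_c}L^{3/2}_\by L^3_\bz}.
\ee

We interpolate between $L^2$ and $L^\infty$. From \eqref{Theta}, \eqref{smooth} and Lemma \ref{lem:mom} we obtain, for any vector $\Phi$ with $m-k$ particles,
\[
\big\|\,\|\Theta_d(\bx')\|\,\big\|_{L^3_{\bx'}}\lesssim\sigma_d^{2/3},\qquad
\big\|\,\|\xi_\bz S\Phi\|\,\big\|_{L^3_\bz}\lesssim t^{-(1+C_0)i/3}\sigma_i^{2/3}\|\Phi\|.
\]
After H\"older's inequality in $\bx'$, we are left with $\|\cR_k\|_*$. The exponents are $2$ for $x$ and $\by_c$, $3/2$ for $\by$ and $\bx'$, and $1$ for $\wt\by$. Lemma \ref{lem:tree} with root $1$ and \eqref{table} give
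\[
\|\cR_k\|_*\lesssim(\log N)^Ct^{-C_0-l/2}N^{r/4}.
\]
The power of $t$ does not depend on $k$. Since $\sigma_i\sigma_d\le\sigma_{i+d}$, we conclude that \eqref{wick} is at most
\be\label{wick2}
C(\log N)^C\,t^{-C_0(l+1)}\,N^{-r/4}\sigma_{i+d}^{2/3}.
\ee

Let $\rho=N^{-\kappa/6}=t^{5C_0}$. We claim that, unless $l=r=2$ and $d=0$,
\be\label{gain}
N^{-r/4}\sigma_{i+d}^{2/3}\lesssim\rho^{\,l+d-1}\sigma.
\ee
Note that $N^{-1/12}\le\rho$ and $\bar\sigma\lesssim\rho^3$. If $i+d\ge2$, then \eqref{gain} follows from $\bar\sigma^2/\sigma\lesssim\sigma+N^{-1/10}\lesssim\rho^3$. If $i+d=1$, then $r\ge1$, and we use $N^{-1/4}\sigma^{2/3}\le N^{-1/12}\sigma$. If $i+d=0$, then $r\ge3$, and we use $N^{-r/4}\le N^{-(r-1)/8}\sigma$.

Since $l+1\le3(l+d-1)$, it follows that \eqref{wick2} is $\cO(t^2\sigma)$, except for the fully contracted term of type $(2,0)$. In particular, all terms with $l+d\ge2$ and $(l,d)\ne(2,0)$ have norm $\cO(t^2\sigma)$.

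\subsection{Proof of Proposition \ref{prop:exp}}

We define $\cC_j\Psi$ to be $\sqrt N$ times the sum of the terms of type $(2,0)$. Thus
\[
(\cC_j\Psi)(x)=N^{-1/2}\sum_{k=3}^K(A^*)^{k-3}\int\tau_k(x,y,z)\,a_y^*a_z^*\,SA^{k+j}\Psi\,dy\,dz,
\]
where $\tau_k$ is $\binom{k-1}2$ times the integral of $u_k$ against $\ph$ in all other variables. We apply Lemma \ref{lem:tree} twice, with the root at $x$ and at $y$. This gives
\be\label{tau}
\|\tau_k\|_2\lesssim N^{1/2},\qquad\|\tau_k\|_{L^2_{y,z}L^1_x}\lesssim N^{1/4}.
\ee
For $k\ge4$, the logarithms are absorbed by the factors $t^{1/2}$ in \eqref{table}. By the first bound, the fully contracted part of $\|\cC_j\Psi\|^2$ is $\cO(1)$. The other parts were estimated in \eqref{wick2}. Hence $\|\cC_j\Psi\|\lesssim1+t^2M^{1/2}$.

Next, let $O$ be $p$ or $e^{-th}$, acting on $x$. The absolute value of its kernel defines a bounded operator on $L^2$, so the estimates with $r=0,1$ remain valid for $O\,\cC_j\Psi$. Moreover, $\|O\|_{L^1\to L^2}\lesssim t^{-3/4}$. The fully contracted part therefore contributes at most
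\[
CN^{-1/2}\|O\tau_k\|_2\lesssim t^{-3/4}N^{-1/4}\lesssim t^2
\]
to the norm. This gives $\|O\,\cC_j\Psi\|\lesssim t^2M^{1/2}$.

We now pass to $\cF_+$. There, a fixed power of $A$ or $A^*$ is a function of $\cN_+$ with values in $[0,1]$, which differs from one by $\cO((\cN_++1)/N)$. On a fixed sector $\cN_+=r-2$, the map $N^{-1/2}\int\tau_k\,a^*a^*$ is bounded, by \eqref{tau}. This gives the last statement in iii).

Finally, we replace all powers of $A$ and $A^*$ by one, both in \eqref{lin} and on the left side of \eqref{pull}. This includes the factor $A^j$ in $\Theta$. By Lemma \ref{lem:mom} and \eqref{abounds}, the error is $\cO(t^{-1/2}\sigma_2)=\cO(t^2\sigma)$. We multiply \eqref{pull} by $\sqrt N$, and we use \eqref{rem} and the bounds on the nonlinear terms. This gives \eqref{exp}. \qed

\end{document}
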